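\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\med}{med}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Sharp moment conditions for eigenvalue fluctuations]{Sharp Moment Conditions for Gaussian Fluctuations of Eigenvalues in Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
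We determine which real symmetric and complex Hermitian Wigner matrices satisfy the central limit theorem of Gustavsson and O'Rourke for individual eigenvalues.

In the bulk, the theorem holds if and only if the entry distribution $\xi$ satisfies $\E[\xi^4;|\xi|\le x]=o(\sqrt{\log x})$. It holds for every index $k$ with $k$ and $n-k$ tending to infinity if and only if, in addition, $x^4\Prob(|\xi|>x)$ is bounded. In particular a finite fourth moment suffices.

We also show that, with no assumption beyond a finite variance, bulk eigenvalues centered at their medians are jointly normal in the limit. The covariance is the logarithmic one of the Gaussian ensembles plus an explicit term due to the large entries.
\end{abstract}

\maketitle

\section{Introduction and Formulation of Results}

An individual eigenvalue of a large Gaussian matrix, other than the few extreme ones, is approximately normal. We ask how much decay of the entries this requires, and what happens in the bulk when that decay is missing.

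\subsection{Wigner Matrices}

\begin{definition}\label{def}
Let $\xi,\zeta$ be centered real random variables with $\E\xi^2=1$ and $\E\zeta^2<\infty$. A Wigner matrix is an $n\times n$ Hermitian matrix $H=(h_{ij})$ with independent entries on and above the diagonal, where
\begin{itemize}
\item $h_{ii}$ is distributed as $\zeta/\sqrt n$;
\item for $i<j$, $h_{ij}$ is distributed as $\xi/\sqrt n$ (the real case, $\beta=1$) or as $(\xi+\ii\xi')/\sqrt{2n}$, with $\xi'$ an independent copy of $\xi$ (the complex case, $\beta=2$).
\end{itemize}
\end{definition}

Normal $\xi$ and $\zeta$ with $\E\zeta^2=2/\beta$ give the GOE and GUE. The matrices in \cite{or} are our $\sqrt{n/2}\,H$.

\subsection{The Semicircle Law and Classical Locations}

Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $H$. Their limiting density is $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$, with distribution function $F$. Define $\gamma_k$ by $F(\gamma_k)=k/n$, and set
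\[
\rho_k=\rho(\gamma_k),\qquad \hat k=\min(k,n+1-k),\qquad
X_k=\frac{\pi\sqrt\beta\,n\rho_k}{\sqrt{\log \hat k}}\,(\lambda_k-\gamma_k).
\]
A sequence $k=k(n)$ is \emph{in the bulk} if $\liminf \hat k/n>0$. Correlations will be described by
\[
R(k,l)=\log^+\frac{\min(\hat k,\hat l)}{1+|k-l|}.
\]

\subsection{Earlier Work}

Gustavsson \cite{gu} proved that $X_k$ is asymptotically standard normal for the GUE, and found the joint limit law of several eigenvalues. O'Rourke \cite{or} did the same for the GOE and GSE. The Four Moment Theorem of Tao and Vu \cite{tv,tv2} carries these results to subexponential entries whose first four moments are Gaussian.

Moment matching was removed in the bulk by Landon and Sosoe \cite{ls} and by Bourgade and Mody \cite{bm}, and near the edge by Bourgade, Erd\H{o}s and Yau \cite{bey} and by Bourgade \cite{bo}. See \cite{lls,mo} for further results with general variance profiles. These papers assume subexponential tails or moments of all orders; \cite{bo} notes that a large finite moment would do.

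Under weak moment assumptions, other statistics are understood. Lee and Yin \cite{ly} proved that the Tracy--Widom law holds exactly when $x^4\Prob(|\xi|>x)\to0$, and Aggarwal \cite{ag} proved bulk universality with $2+\epsilon$ moments. For tails $x^{-\alpha}$ with $2<\alpha<4$, Benaych-Georges and Maltsev \cite{bgm} showed that the normalized trace of the resolvent at a fixed non-real point has Gaussian fluctuations of order $n^{-\alpha/4}$; see also \cite{lm}. Transitions beyond the fourth moment for random determinants are studied in \cite{lssx}. We know of no earlier sharp condition for individual eigenvalues away from the extreme ones.

\subsection{Main Results}

The two relevant conditions are
\begin{gather}
\E\big[\xi^4;\,|\xi|\le x\big]=o\big(\sqrt{\log x}\big)\quad\text{as }x\to\infty,\tag{M}\label{M}\\
\sup_{x>0}x^4\,\Prob(|\xi|>x)<\infty.\tag{T}\label{T}
\end{gather}
Both hold if $\E\xi^4<\infty$.

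\begin{theorem}[The bulk]\label{thm:bulk}
For a Wigner matrix, the following are equivalent.
\begin{enumerate}
\item[(a)] Condition \eqref{M} holds.
\item[(b)] $X_k\to N(0,1)$ in distribution for every sequence $k$ in the bulk.
\item[(c)] $X_k\to N(0,1)$ in distribution for $k=\lfloor nF(1)\rfloor$.
\end{enumerate}
In that case, if $k_1,\dots,k_d$ are in the bulk and $R(k_a,k_b)/\log n\to\Lambda_{ab}$, then $(X_{k_1},\dots,X_{k_d})\to N(0,\Lambda)$ in distribution.
\end{theorem}

\begin{theorem}[The whole spectrum]\label{thm:all}
We have $X_k\to N(0,1)$ in distribution for every sequence with $\hat k\to\infty$ if and only if \eqref{M} and \eqref{T} both hold. In that case $(X_{k_1},\dots,X_{k_d})\to N(0,\Lambda)$ in distribution whenever every $\hat k_a\to\infty$ and
\[
R(k_a,k_b)\big/\sqrt{\log\hat k_a\log\hat k_b}\longrightarrow\Lambda_{ab}.
\]
\end{theorem}

The next theorem has no moment hypothesis beyond Definition \ref{def}. For $|E|<2$ and $u\ge0$ put
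\[
\varphi_E(u)=E\rho(E)\int_0^u\frac{\ud x}{1+(2-E^2)x+x^2},\qquad \psi_E(u)=\varphi_E(u)-E\rho(E)u.
\]
With $h=h_{12}$, define
\begin{gather*}
V(k,l)=\frac{n^2}2\E\big[\varphi_{\gamma_k}(|h|^2)\varphi_{\gamma_l}(|h|^2)\big],\qquad
\Sigma(k,l)=\frac{R(k,l)}{\beta\pi^2}+V(k,l),\\
L_n=n^2\,\E\min(|h|^4,|h|^2).
\end{gather*}

\begin{theorem}[The bulk for every entry distribution]\label{thm:gen}
Let $H$ be any Wigner matrix. Let $k_1,\dots,k_d$ be in the bulk, let $\sigma_a^2=\Sigma(k_a,k_a)$, and suppose that $\Sigma(k_a,k_b)/(\sigma_a\sigma_b)\to\Lambda_{ab}$. Then
\[
\left(\frac{n\rho_{k_a}\,(\lambda_{k_a}-\med\lambda_{k_a})}{\sigma_a}\right)_{a=1}^d\longrightarrow N(0,\Lambda)
\]
in distribution, where $\med$ denotes any median. Moreover, for $k$ in the bulk,
\begin{equation}\label{median}
n\rho_k(\med\lambda_k-\gamma_k)=\frac{n^2}2\E\psi_{\gamma_k}(|h|^2)+o\big(L_n+\sqrt{\log n}\big).
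\end{equation}
\end{theorem}

\begin{remark}
If $\Prob(|\xi|>x)\sim x^{-4}(\log x)^{-a}$, then \eqref{M} holds exactly when $a>1/2$. For $0<a\le1/2$ the Gaussian variance is still correct, but the centering is not.

Next suppose that $\Prob(\sqrt n|h|>x)\sim cx^{-\alpha}$ and $\gamma_k\to\gamma\in(-2,2)$. For $\alpha=4$, Theorem \ref{thm:gen} gives the asymptotic variance
\[
\frac{\log n}{n^2}\left(\frac4{\beta(4-\gamma^2)}+c\gamma^2\right).
\]
For $2<\alpha<4$ and $\gamma\ne0$ it gives normal fluctuations of order $n^{-\alpha/4}$. On the other hand, if $k=n/2+O(\sqrt n)$ then $V(k,k)\to0$. Thus the middle eigenvalue fluctuates as in the Gaussian case for \emph{every} entry distribution with finite variance.
\end{remark}

\begin{remark}
If $|k_a-k_b|=n^{\theta+o(1)}$ in the bulk, then $\Lambda_{ab}=1-\theta$ in Theorem \ref{thm:bulk}, as in \cite{gu,or}. Near the edge we center at the exact quantile, as in \cite{bo}. The two-term expansion of $\gamma_k$ used in \cite{gu,or} may be substituted when $\hat k\le n^{2/5}$. The fourth moment correction to $\E\lambda_k$ predicted in \cite{tv3} and proved in \cite{ls} is the light-tailed counterpart of \eqref{median}. We do not treat quaternion matrices.
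\end{remark}

\subsection{Method}

We keep the large entries of $H$ and replace the others by essentially Gaussian ones. This gives a matrix $H'=B+\sqrt t\,W$ with $W$ Gaussian and $t\to1$. Given $B$, we prove a central limit theorem for $H'$ in Section \ref{sec:clt}. It depends on $B$ only through a global linear statistic, which is computed in Section \ref{sec:B}. Section \ref{sec:comp} compares $H$ with $H'$. Since the thresholds are logarithmic, no step may lose a factor $n^\epsilon$.

Several ideas are borrowed. Following the resolvent along characteristics comes from \cite{hl,sw,bo}. The replacement method with a cutoff is that of \cite{tv,eyy}, and large entries are treated separately in \cite{ly,ag}. Lower bounds on the imaginary part of a Schur complement appear in \cite{esy}, and induction on scales with moment bounds in \cite{cms}. The reduction to the diagonal of the resolvent in Section \ref{sec:B} is in the spirit of \cite{bgm}. The results we quote are collected in Appendix \ref{app}.

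\section{Separating the Large Entries}\label{sec:setup}

We write $\lesssim$ and $\asymp$ for inequalities up to constants independent of $n$. Let $m(z)=\int\rho(x)(x-z)^{-1}\ud x$. Then $z=-m-1/m$ and $|m|\le1$. For $z=E+\ii\eta$ with $|E|<2$ and $0<\eta\le1$,
\[
\Im m\asymp|1-m^2|\asymp\sqrt{2-|E|+\eta}.
\]
Also $\rho_k\asymp(\hat k/n)^{1/3}$ when $\hat k\to\infty$. With $m=m(E+\ii0)$,
\[
\pi\varphi_E(u)=\Im\log(1-um^2),\qquad \pi\psi_E(u)=\Im\big[\log(1-um^2)+um^2\big].
\]
Put $L_n^\circ=n^2\E\min(|h|^4,1)$, so that $1\lesssim L_n^\circ\le L_n=o(n)$. In the bulk $|\varphi_E(u)|\asymp|E|\min(u,1)$, and hence $V(k,k)\asymp\gamma_k^2L_n^\circ$. A dyadic decomposition of $\{|\xi|>\sqrt n\}$ shows that \eqref{M} is equivalent to $L_n=o(\sqrt{\log n})$.

\subsection{Two Settings}

We fix $d$ sequences of indices $k_a$ and work in one of the following settings.
\begin{itemize}
\item[(I)] $H$ is any Wigner matrix, the $k_a$ are in the bulk, and $\Sigma$ is as above.
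\item[(II)] Each $\hat k_a\to\infty$, and we redefine $\Sigma=R/(\beta\pi^2)$. The laws of $\xi,\zeta$ may depend on $n$. The family $\xi^2$ is uniformly integrable, $\E\zeta^2$ is bounded, $\E\xi^4=o(\sqrt{\log n})$, and $|\xi|,|\zeta|\le c_0\sqrt n$ with $c_0=10^{-6}$.
\end{itemize}
In both settings put
\[
\sigma_a^2=\Sigma(k_a,k_a),\qquad r=\min_a(\log\hat k_a)^{1/4},\qquad K=r^{1/9},\qquad L_n'=L_n+K^8.
\]
Thus $K\to\infty$, $K^8=o(r)$, $r=o(\sigma_a)$ and $\sigma_a=o(\hat k_a)$.

\subsection{A Gaussian Divisible Model}

Define $Y=\xi$ if $|\xi|>K$, and $Y=Y^\circ$ otherwise. Here $Y^\circ$ is an independent two-valued variable with variance $1/K$, whose first and third moments are those of $\xi$ conditioned on $|\xi|\le K$. A centered two-valued law with variance $w$ and third moment $c_3$ sits on the roots of $x^2-(c_3/w)x-w$. Hence $Y^\circ$ exists and $|Y^\circ|\lesssim K^2$. We have
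\[
\E Y=0,\qquad 1/K\lesssim\tau:=\E Y^2\to0,\qquad t:=1-\tau.
\]
Let $B=(b_{ij})$ be obtained from $H$ by replacing each copy of $\xi$ by the corresponding copy of $Y$. The diagonal is unchanged, and
\begin{equation}\label{bh}
\big||b_{ij}|^2-|h_{ij}|^2\big|\lesssim K^4/n.
\end{equation}
Finally let $H'=B+\sqrt t\,W$, where $W$ is an independent GOE or GUE matrix.

\subsection{Free Convolution}\label{sec:free}

Let $\mu$ be a probability measure with finite variance and Stieltjes transform $g$, and put $\ell(\omega)=n\int\log(x-\omega)\ud\mu(x)$. By \ref{biane} in the appendix, for each $z\in\C^+$ there is a unique $\omega=\omega(z)\in\C^+$ with $\omega-tg(\omega)=z$. Moreover $g(\omega(z))$ is the Stieltjes transform of the free convolution $\mu_t$ of $\mu$ with the semicircle law of variance $t$. Define
\[
\Psi(z)=\ell(\omega)+\frac{n(\omega-z)^2}{2t}=\ell(\omega)+\frac{nt}2g(\omega)^2.
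\]
The middle expression is stationary in $\omega$ at $\omega(z)$. So $\Psi'=-ng(\omega)$, and comparing at infinity gives $\Psi(z)=n\int\log(x-z)\ud\mu_t(x)$. In particular $n\mu_t(-\infty,E]=-\frac1\pi\Im\Psi(E+\ii0)$.

We use three choices of $\mu$, and list the distribution function of $\mu_t$ last:
\begin{itemize}
\item the empirical spectral measure $\mu_B$ of $B$, with $g,\ell,\omega,\Psi,F_B$;
\item its expectation, with $g_{\rm av},\ell_{\rm av},\omega_{\rm av},\Psi_{\rm av},F_{\rm av}$;
\item the semicircle law of variance $\tau$, with $g_0,\ell_0,\omega_0,\Psi_0,F$.
\end{itemize}

\begin{lemma}\label{lem:stab}
Let $z=E+\ii\eta$ with $|E|<2$ and $0<\eta\le1$, and let $\varrho=\Im m(z)$. Let $\mathbb D$ be the disc with center $\omega_0(z)$ and radius $c_1\varrho$, where $c_1$ is a small constant. Suppose that $g_1$ is a Stieltjes transform with $\epsilon:=\sup_{\mathbb D}|g_1-g_0|=o(\varrho^2)$. Then
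\[
|\omega_1-\omega_0|+|g_1(\omega_1)-m(z)|\lesssim\epsilon/\varrho.
\]
On the concentric disc of half the radius, $J_1(\omega)=\omega-tg_1(\omega)$ satisfies $|J_1(\omega)-J_1(\omega')|\asymp\varrho|\omega-\omega'|$, and it takes every value within $c\varrho^2$ of $z$. If $g_2$ is a second such transform, then
\begin{equation}\label{stat}
\Psi_2(z)-\Psi_1(z)=\ell_2(\omega_1)-\ell_1(\omega_1)+O\big(n\varrho^{-2}\sup\nolimits_{\mathbb D}|g_2-g_1|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\omega_0=z+tm=-1/m-\tau m$, so $|\omega_0|\ge1-\tau$ and $\Im\omega_0\ge\varrho/2$. Further, $J_0'(\omega_0)=(1-m^2)/(1-\tau m^2)$ has modulus $\asymp\varrho$, and $J_0''$ is bounded on $|\omega|\ge1/2$. For small $c_1$, Cauchy's estimate therefore gives $|J_1'-J_0'(\omega_0)|\le|J_0'(\omega_0)|/2$ on the smaller disc. Rouch\'e's theorem and the uniqueness of $\omega_1$ now give the first claims, because $g_1(\omega_1)=(\omega_1-z)/t$. Likewise $|\omega_2-\omega_1|\lesssim\sup_{\mathbb D}|g_2-g_1|/\varrho$, and \eqref{stat} follows from stationarity.
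\end{proof}

Since $\E\int x^2\ud\mu_B\lesssim\tau$, all of $g$, $g_{\rm av}$, $g_0$ tend to $-1/\omega$ locally uniformly in $\C^+$ (the first in probability). So for $E$ in a compact subset of $(-2,2)$ the lemma applies to $g_{\rm av}$, and to $g$ with probability tending to one. In particular $F_{\rm av}'\to\rho$ uniformly on such sets, and $F_{\rm av}\to F$.

\subsection{The Counting Function}

Put $F_*=F_{\rm av}$ in setting (I) and $F_*=F$ in setting (II). Fix real numbers $x_a$, and let $E_a$ be any energies with
\begin{equation}\label{Ea}
nF_*(E_a)=k_a+(x_a+o(1))\sigma_a.
\end{equation}
Let $\cN(E)=\#\{i:\lambda_i\le E\}$. All three theorems will follow from the next statement and the calculations of Section \ref{sec:B}.

\begin{proposition}\label{prop:main}
In either setting, suppose that $\Sigma(k_a,k_b)/(\sigma_a\sigma_b)\to\Lambda_{ab}$. Then $\big((\cN(E_a)-nF_*(E_a))/\sigma_a\big)_a\to N(0,\Lambda)$ in distribution.
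\end{proposition}

We smooth $\cN$ as follows. For a probability measure $\nu$ with Stieltjes transform $s$, and $z=E+\ii\eta$, put
\[
\cN^*_\nu(z)=-\frac n\pi\Big(\Im\int\log(x-z)\ud\nu(x)+\eta\Re s(z)\Big).
\]
The function $\frac1\pi\big(\operatorname{arccot}x-\frac x{1+x^2}\big)-\mathbf 1_{x\le0}$ is $O(1/(1+x^2))$. Hence
\begin{equation}\label{smooth}
\big|n\nu(-\infty,E]-\cN_\nu^*(z)\big|\lesssim n\eta\Im s(z).
\end{equation}
For the spectral measure of a matrix $A$ we write $\cN_A^*$ and $s_A$. We shall use the points
\[
z_a=E_a+\ii\eta_a,\qquad \eta_a=\frac r{n\rho(E_a)}.
\]
Note that $\eta_a=o(\rho(E_a)^2)$ and $\Im m(z_a)\asymp\rho(E_a)\asymp\rho_{k_a}$.

\section{A Central Limit Theorem for Gaussian Perturbations}\label{sec:clt}

In this section $B$ is an arbitrary deterministic Hermitian matrix, and constants are absolute. We realize $H'$ as $B+W_t$, where $W_u$ is a matrix Brownian motion distributed at time $u$ as $\sqrt u\,W$.

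\begin{proposition}\label{prop:dbm}
Let $z=E+\ii\eta$, $\omega=\omega(z)$, $v=\Im g(\omega)$ and $N=n\eta v$, and suppose that $N$ is large. There are a continuous martingale $M^z$ started at $0$ and an event of probability at least $1-C/N$ on which
\[
|s_{H'}(z)-g(\omega)|\le vN^{-1/2},\qquad \Im\tr\log(H'-z)=\Im\Psi(z)+M^z_t+O(1).
\]
On the intersection of the events for two such points $z,\tilde z$,
\begin{equation}\label{cov}
\langle M^z,M^{\tilde z}\rangle_t=\frac1\beta\log\left|\frac{\omega-\overline{\tilde\omega}}{z-\overline{\tilde z}}\cdot\frac{z-\tilde z}{\omega-\tilde\omega}\right|+O(1).
\end{equation}
When $z=\tilde z$, the last quotient means $1-tg'(\omega)$.
\end{proposition}

\begin{proof}
Let $G$ and $s$ be the resolvent and Stieltjes transform of $B+W_u$, and let $e=2/\beta-1$. At a fixed point $z$, It\^o's formula reads
\begin{equation}\label{ito}
\ud\tr\log(B+W_u-z)=\tr(G\,\ud W_u)-\tfrac12(ns^2+es')\,\ud u.
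\end{equation}
For functions $P,Q$ of $B+W_u$, the covariation of $\tr(P\,\ud W_u)$ and $\tr(Q\,\ud W_u)$ is $\frac2{\beta n}\tr(PQ)\,\ud u$. Differentiating \eqref{ito} in $z$ gives equations for $s$ and $s'$.

We evaluate everything on the line $z_u=\omega-ug(\omega)$, which ends at $z_t=z$. Let $m_u$ be the Stieltjes transform of the free convolution at time $u$. Then $m_u(z_u)=g(\omega)$ and $m_u'(z_u)=g'(\omega)/(1-ug'(\omega))$. Put
\begin{gather*}
\eta_u=\Im z_u,\qquad N_u=n\eta_uv,\qquad \theta=\log(\eta_0/\eta_u),\qquad a=\eta_um_u'/v,\\
p=n\eta_u(s-m_u),\qquad q=n\eta_u^2(s'-m_u').
\end{gather*}
Then $\ud\theta=v\,\ud u/\eta_u$, $N_u=N_0e^{-\theta}$, $|a|\le1$, and $p=q=0$ at time $0$. The equations are
\begin{align*}
\ud p&=\Big[\Big(a-1+\frac q{N_u}\Big)p+\frac e2\,\frac{\eta_u^2s''}v\Big]\ud\theta+\ud M_1,\\
\ud q&=\Big[\Big(2a-2+\frac q{N_u}\Big)q+p\,\frac{\eta_u^2s''}v+\frac e2\,\frac{\eta_u^3s'''}v\Big]\ud\theta+\ud M_2,
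\end{align*}
with martingales $M_1,M_2$.

\emph{Step 1: the source terms.} The identity $|w|^{-2}-\Re w^{-2}=2(\Im w)^2|w|^{-4}$ gives
\[
b:=\frac{2\eta_u^3}{nv}\tr|G|^4=\frac{\Im s-\eta_u\Re s'}v=b_0+\frac{\Im p-\Re q}{N_u},\qquad b_0:=1-\Re a\in[0,2].
\]
Stop the process when $|p|^2+|q|^2$ reaches $N_u$. Until then $\Im s\le2v$ and $b\le b_0+2N_u^{-1/2}$. By Cauchy--Schwarz $\eta_u^2|s''|/v\le2\sqrt b$. Also $\eta_u^3|s'''|/v\le3b$, and $\ud\langle M_i,\overline{M_i}\rangle\le4b\,\ud\theta$.

We claim that $\sqrt b\lesssim b_0+f$ for a bounded deterministic function $f\ge N_u^{-1/4}$ with $\int f\,\ud\theta\lesssim1$. If $g'(\omega)=0$, then $b_0=1$ and this is clear. Otherwise write $a=T/(T+\kappa)$, where $T=\eta_u/v$ and $\kappa=1/g'(\omega)-\Im\omega/v$ is constant. For $T\le|\kappa|/3$ we have $b_0\ge1/2$. For $T>|\kappa|/3$ we have $b_0\lesssim|\kappa|/T$. Since $T$ is proportional to $e^{-\theta}$, we may take $f=N_u^{-1/4}+(|\kappa|/T)^{1/2}\mathbf 1_{T>|\kappa|/3}$.

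\emph{Step 2: second moments.} Before stopping, the drifts of $|p|^2$ and $|q|^2$ in the time $\theta$ are at most
\begin{gather*}
(-2b_0+2f)|p|^2+C(b_0+f)(|p|+1),\\
(-4b_0+2f)|q|^2+C(b_0+f)(|p||q|+|q|+1),
\end{gather*}
respectively. For a large constant $A$, the drift of $U=A|p|^2+|q|^2$ is thus at most
\[
-b_0U+Cb_0+Cf(1+U).
\]
The coefficients $b_0,f$ are deterministic. Gronwall's inequality therefore gives $\E[U;\text{ not yet stopped}]\lesssim1$ at all times.

The drift of $U/N_u$ is at most $C(1+U)/N_u$, and $\int\ud\theta/N_u\le1/N$. By optional stopping, the process is stopped with probability at most $C/N$. By Markov's inequality we may also assume $\int|p|^2N_u^{-1}\ud\theta\le1$, at the same cost. These two requirements define the event. On it, for all $u\le t$,
\begin{equation}\label{along}
|s-m_u|+\eta_u|s'-m_u'|\lesssim vN_u^{-1/2},
\end{equation}
and the bound on $s-m_u$ holds with constant $1$.

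\emph{Step 3: the logarithm.} Along $z_u$, the drift in \eqref{ito} becomes
\[
\tfrac n2g(\omega)^2-\tfrac n2(s-m_u)^2-\tfrac e2s'.
\]
The first term integrates to $\Psi(z)-\ell(\omega)$. The second contributes at most $\int|p|^2N_u^{-1}\ud\theta\le1$. By \eqref{along}, $\int s'\ud u=-\log(1-tg'(\omega))+O(1)$. This has bounded imaginary part, since $t|g'(\omega)|\le tv/\Im\omega<1$. We take $M^z=\Im\int\tr(G(z_u)\,\ud W_u)$.

\emph{Step 4: the covariation.} For $w_u=\tilde z_u$ or $w_u=\overline{\tilde z_u}$, the two complex martingales have covariation
\[
\frac2\beta\int_0^t\frac{s(z_u)-s(w_u)}{z_u-w_u}\ud u.
\]
If $s$ is replaced by $m_u$, the integrand is $-\partial_u\log(z_u-w_u)$, and polarization gives \eqref{cov}.

The error in the integrand is $O(vN_u^{-1/4}/\eta_u+\tilde v\tilde N_u^{-1/4}/\tilde\eta_u)$, which has a bounded integral. Indeed, this follows at once from \eqref{along} if $|z_u-w_u|$ exceeds both $\eta_uN_u^{-1/4}$ and $\tilde\eta_u\tilde N_u^{-1/4}$. Otherwise, say $|z_u-w_u|\le\eta_uN_u^{-1/4}$. Then both difference quotients are within $O(|z_u-w_u|v/\eta_u^2)$ of the derivatives at $z_u$, and \eqref{along} applies to those.
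\end{proof}

\section{Calculations for the Large Entries}\label{sec:B}

We now compute $F_B(E_a)$. In setting (II) we first need to know that $B$ is small.

\begin{lemma}\label{lem:cluster}
Let $(a_{ij})_{i<j}$ be independent and centered, with $\E|a_{ij}|^4\le n^{-2}\log n$. Join $i$ and $j$ when $|a_{ij}|>n^{-1/10}$. With probability $1-O(n^{-149})$, every component of this graph has at most $300$ vertices. Given the graph, the entries off its edges are independent, with mean $O(n^{-3/2})$ and variance $\E|a_{ij}|^2+O(n^{-3/2})$.

In setting (II), $\|B\|\le1/100$ with probability $1-O(n^{-149})$.
\end{lemma}

\begin{proof}
Each edge has probability at most $n^{-3/2}$. So the expected number of trees with $300$ edges is $O(n^{301-450})$. The conditional moments follow from the fourth moment bound.

For $B$, the diagonal together with the entries on the edges has norm at most $300c_0$. The conditional mean of the rest has norm $O(n^{-1/2})$. By \ref{bvh}, the centered remainder has norm at most $C\sqrt\tau+o(1)+10^{-3}$, except with probability $Cn\exp(-cn^{1/5})$.
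\end{proof}

We consider two kinds of points $\omega$:
\begin{itemize}
\item[(i)] $y:=\Im\omega\ge c>0$ and $\Re\omega$ bounded;
\item[(ii)] in setting (II) only, $|\omega|=1/3$ and $\Im\omega\ge1/n$; here we put $y=1$.
\end{itemize}
In case (ii) every quantity below is deterministically $O(n^{20})$, so in pointwise estimates we may assume $\|B\|\le1/100$. Then in both cases the resolvents of $B$, of its minors, and of $B$ with one entry set to zero are $O(1/y)$ in norm.

Let $G$ be any one of these resolvents. If $\tilde B$ is the matrix in question, then $G+1/\omega=G\tilde B/\omega$. Hence
\begin{equation}\label{Gnear}
\E\|(G+1/\omega)e_i\|^2\lesssim\tau.
\end{equation}
If $G$ is the resolvent of $B$ with the entry $ij$ set to zero, $i\ne j$, then also
\begin{equation}\label{Goff}
\E|G_{ij}|^2+\E|(G^2)_{ij}|^2\lesssim1/n.
\end{equation}
For the resolvent of $B$ itself, \eqref{Goff} follows from exchangeability. The two resolvents differ by $O(n^{-1/2})$ on the event $|b_{ij}|\le2n^{-1/2}$, which is independent of $G$ and has probability at least $1/2$.

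Finally,
\begin{equation}\label{varg}
\var g(\omega)\lesssim1/n\ \text{ in case (i)},\qquad \var g(\omega)\lesssim L_n'/n^2\ \text{ in case (ii)}.
\end{equation}
The first bound is the Efron--Stein inequality over rows, with interlacing. The second is the Efron--Stein inequality over entries. There, inserting $b=b_{ij}$ changes the trace of the resolvent by $O(|b||(G^2)_{ij}|+|b||(G^2)_{ji}|+|b|^2)$, and inserting $b_{ii}$ changes it by $O(|b_{ii}|)$.

\subsection{The Mean}

\begin{lemma}\label{lem:mean}
With $u=|h|^2$, uniformly in cases (i) and (ii),
\[
n(g_{\rm av}-g_0)(\omega)=-n^2\E\frac{u^2}{\omega^3(\omega^2-u)}+y^{-2}\big(O(K^8)+o(L_n)\big).
\]
The main term is $O(y^{-2}L_n)$.
\end{lemma}

\begin{proof}
Let $G$ be the resolvent of $B$ without its first row and column. Put $u_j=|b_{1j}|^2$ and $f(w)=1/w$. Schur's formula gives $g_{\rm av}=\E f(D-Q)$, where
\[
D=b_{11}-\omega-\sum_ju_jG_{jj},\qquad Q=\sum_{j\ne l}b_{1j}G_{jl}b_{l1}.
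\]
Let $D_0=-\omega-\frac\tau n\tr G$. All arguments of $f$ below lie in $\{\Im w\le-y\}$ in case (i), and within $1/10$ of $-\omega$ in case (ii). On these convex sets the derivatives of $f$ are $O(y^{-2})$.

Given $G$, the variable $Q$ is centered, and $\E|Q|^2\lesssim1/n$. Separating $u_j\le1$ from $u_j>1$ gives $\E\min(1,|D-D_0|^2)\lesssim L_n'/n$. Therefore
\[
\E f(D-Q)-\E f(D)=-\E\big[Q(f'(D)-f'(D_0))\big]+O(y^{-2}/n)=O\big(y^{-2}\sqrt{L_n'}/n\big).
\]
Here $\sqrt{L_n'}\le K+L_n'/K$, so this is an admissible error. Removing $b_{11}$ from $D$ costs $O(y^{-2}/n)$.

Next replace the $u_j$ by their mean $\tau/n$, one at a time. Put
\[
\mathcal R(w,x,u)=f(w-ux)-f(w)+f'(w)ux.
\]
This function and its gradient in $(w,x)$ are $O(y^{-2}\min(u^2,u))$. The $j$th replacement lowers the expectation by $\E\mathcal R(D_j,G_{jj},u_j)+O(y^{-2}n^{-2})$. Here $D_j$ is the current value of $D$ without its $j$th term, so $(D_j,G_{jj})$ is independent of $u_j$. Since $\E|D_j+\omega|\lesssim\tau$, \eqref{Gnear} allows us to replace $(D_j,G_{jj})$ by $(-\omega,-1/\omega)$, at a total cost of $O(y^{-2}\sqrt\tau L_n'/n)$. By \eqref{bh} we may then replace $u_j$ by $u$, at a total cost of $O(y^{-2}K^8/n)$. Note that
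\[
\mathcal R(-\omega,-1/\omega,u)=-\frac{u^2}{\omega^3(\omega^2-u)}.
\]

By interlacing and \eqref{varg}, $\E f(D_0)=f(-\omega-\tau g_{\rm av})+O(y^{-2}/n)$. Finally subtract the equation $g_0=f(-\omega-\tau g_0)$. The coefficient of $g_{\rm av}-g_0$ in the result is $1+O(\tau)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:shift}
In setting (I), uniformly for $E$ in compact subsets of $(-2,2)$,
\[
n(F_{\rm av}(E)-F(E))=-\frac{n^2}2\E\psi_E(|h|^2)+O(K^8)+o(L_n).
\]
\end{lemma}

\begin{proof}
Integrating Lemma \ref{lem:mean} along a vertical ray gives
\[
(\ell_{\rm av}-\ell_0)(\omega)=\frac{n^2}2\E\Big[\log\Big(1-\frac u{\omega^2}\Big)+\frac u{\omega^2}\Big]+O(K^8)+o(L_n).
\]
Apply \eqref{stat} with $g_1=g_0$ and $g_2=g_{\rm av}$, and let $\eta\downarrow0$. The error there is $O(L_n'^2/n)=o(L_n')$. Moreover $\omega_0=-1/m(E)+O(\tau)$, and the $\omega$-derivative of the bracket is $O(\min(u^2,u))$.
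\end{proof}

\begin{lemma}\label{lem:edge}
In setting (II), with probability tending to one, Lemma \ref{lem:stab} applies to $g$ at all the points $E_a+\ii\eta$, $0<\eta\le1$. Moreover $n(F_B(E_a)-F(E_a))=o_\Prob(\sigma_a)$.
\end{lemma}

\begin{proof}
Work on the event $\|B\|\le1/100$. By Lemma \ref{lem:mean} and \eqref{varg}, the integral of $n|g-g_0|$ over the circle $|\omega|=1/3$ has expectation $O(L_n')$; the arcs with $|\Im\omega|<1/n$ contribute $O(1)$. Cauchy's formula gives
\[
\sup_{|\omega|\ge1/2}n|\omega|^2|g-g_0|=O_\Prob(L_n').
\]
Since $n\rho_{k_a}^2\gtrsim n^{1/3}$, the first claim follows.

The function $\ell-\ell_0$ is analytic in $|\omega|\ge1/2$, real on the real axis, and zero at infinity. Hence $\Im(\ell-\ell_0)(\omega_0)=O_\Prob(L_n'\Im\omega_0)$. By \eqref{stat},
\[
n(F_B-F)(E_a)=O_\Prob(L_n'\rho_{k_a})+o_\Prob(1).
\]
Now $K^8=o(\sigma_a)$. If $\hat k_a\ge\sqrt n$, then $L_n=o(\sigma_a)$. Otherwise $L_n\rho_{k_a}\to0$.
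\end{proof}

\subsection{Fluctuations in the Bulk}

For the rest of this section we are in setting (I). The middle of the spectrum needs the following estimate, which says that the resolvent is almost purely imaginary on the imaginary axis.

\begin{lemma}\label{lem:angle}
Let $y\ge1/2$. Let $G$ be the resolvent at $\ii y$ of $B$, or of $B$ with one entry set to zero. Then $\alpha_i=|\Re G_{ii}|/|G_{ii}|$ satisfies $\E\alpha_i^2\lesssim1/(ny^2)$.
\end{lemma}

\begin{proof}
Let $\alpha^*$ be the largest value of $\E\alpha_i^2$ over all $i$ and all principal minors of these matrices. For any one of them write $1/G_{ii}=D-Q$ as above, in terms of the resolvent $G'$ with row and column $i$ removed. Let $\alpha_j'$ correspond to $G'$. Since $|D|\ge y$,
\[
\alpha_i\le\frac{2|Q|+|b_{ii}|}y+\min\Big(1,\frac{\sum_ju_j|\Re G'_{jj}|}{y+\sum_ju_j\Im G'_{jj}}\Big).
\]
If $\alpha_j'\le1/2$, then $|\Re G'_{jj}|\le2\alpha_j'\Im G'_{jj}$. The weights $u_j\Im G'_{jj}/(y+\sum_lu_l\Im G'_{ll})$ have sum at most $1$, and each is at most $u_j/y^2$. So by Cauchy--Schwarz, the square of the contribution of these $j$ is at most $4y^{-2}\sum u_j\alpha_j'^2$. For the other $j$, use $|\Re G'_{jj}|\le4\alpha_j'^2/y$ and $\min(1,x)^2\le x$. We obtain
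\[
\alpha_i^2\lesssim y^{-2}\Big(|Q|^2+b_{ii}^2+\sum_ju_j\alpha_j'^2\Big).
\]
Thus $\alpha^*\le C/(ny^2)+C\tau\alpha^*$. Since $\tau\to0$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:var}
Let $\Theta(\omega)=\Im\ell(\omega)-\sum_{i<j}\Im\log(1-|b_{ij}|^2/\omega^2)$. On compact subsets of $\C^+\cap\{3/4\le|\omega|\le5/4\}$,
\[
\var\Theta(\omega)\lesssim1+\tau(\Re\omega)^2(L_n^\circ+K^8).
\]
\end{lemma}

\begin{proof}
We use the Efron--Stein inequality over entries. The diagonal contributes $O(1)$. Fix $i<j$ and put $b=b_{ij}$. Let $G$ be the resolvent with this entry set to zero, let $G_S$ be its $2\times2$ block on $\{i,j\}$, and put $G_{\rm off}=|G_{ij}|+|G_{ji}|$. Inserting $b$ changes $\ell$ by the logarithm of
\begin{equation}\label{det}
1+bG_{ji}+\bar bG_{ij}+|b|^2(G_{ij}G_{ji}-G_{ii}G_{jj}).
\end{equation}
The resulting change $\Delta$ of $\Theta$ satisfies $|\Delta|\lesssim\min(1,|b|)$. We claim that, on any compact subset of $\C^+$,
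\[
|\Delta|\lesssim|b|G_{\rm off}+\min(|b|^2,1)\,\|G_S+1/\omega\|.
\]
For small $|b|$ this follows by expanding \eqref{det}. For $|b|\ge c$ we may assume that $P=G_S^{-1}+\omega$ is small. Let $A$ be the $2\times2$ Hermitian matrix with off-diagonal entry $b$ and zero diagonal. Then \eqref{det} equals $\det(P+A-\omega)/\det(P-\omega)$. Since $\|(A-\omega)^{-1}\|\lesssim1$, its logarithm is within $O(\|P\|)$ of the value at $P=0$, which is $\log(1-|b|^2/\omega^2)$. This proves the claim. By \eqref{Gnear} and \eqref{Goff},
\begin{equation}\label{crude}
\var\Theta(\omega)\lesssim1+\tau(L_n^\circ+K^8).
\end{equation}

Now let $\omega=\ii y$ with $1/2\le y\le2$, so that $\Theta=\Im\ell$. If $\alpha_i,\alpha_j$ and $|b|G_{\rm off}$ are all at most $1/10$, then $1-|b|^2G_{ii}G_{jj}$ has modulus at least $1$ and argument $O(|b|(\alpha_i+\alpha_j))$. In that case \eqref{det} gives
\[
|\Delta|\lesssim|b|(\alpha_i+\alpha_j+G_{\rm off}).
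\]
In the other cases this bound follows from $|\Delta|\lesssim\min(1,|b|)$. By Lemma \ref{lem:angle} and \eqref{Goff}, $\var\Theta(\ii y)\lesssim1$.

Finally, $\Theta-\E\Theta$ is harmonic, so its gradient also obeys \eqref{crude}. If $|\Re\omega|\le1/2$, integrate horizontally from the imaginary axis. Otherwise \eqref{crude} is enough.
\end{proof}

\begin{lemma}\label{lem:bulk}
In setting (I),
\[
n(F_B(E_a)-F_{\rm av}(E_a))=-\sum_{i<j}\big(\varphi_{\gamma_{k_a}}(|h_{ij}|^2)-\E\varphi_{\gamma_{k_a}}(|h_{ij}|^2)\big)+o_\Prob(\sigma_a).
\]
\end{lemma}

\begin{proof}
We drop the index $a$. Put $\omega=\omega_{\rm av}(E+\ii0)$ and $\omega_*=-1/m(\gamma_k)$, so that $\Re\omega_*=\gamma_k/2$. By \eqref{varg} and Cauchy's formula, the error in \eqref{stat} for the pair $g_{\rm av},g$ is $O_\Prob(1)$. So the left side equals
\[
-\tfrac1\pi\big(\Im\ell(\omega)-\E\Im\ell(\omega)\big)+O_\Prob(1).
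\]

By Lemma \ref{lem:stab}, $\omega-\omega_*\to0$. We claim that also
\begin{equation}\label{realpart}
\Re\omega-\gamma_k/2=o(|\gamma_k|)+O(n^{-1/2}).
\end{equation}
It suffices to treat the case $\gamma_k\to0$, in which $\omega\to\ii$. We have $F_{\rm av}(E)=I(\omega)$, where
\[
I=-\frac1\pi\Im\Big(\frac{\ell_{\rm av}}n+\frac t2g_{\rm av}^2\Big).
\]
Lemma \ref{lem:angle} gives $|\Re g_{\rm av}(\ii y)|\lesssim y^{-2}n^{-1/2}$. Integrating in $y$, we get $I(\ii y)=1/2+O(n^{-1/2})$ for $y$ near $1$. Since $g_{\rm av}\to-1/\omega$, the horizontal derivative of $I$ is $2/\pi+o(1)$ within distance $o(1)$ of $\ii$. Since $\sigma\lesssim\sqrt n$, \eqref{Ea} gives
\[
k/n-1/2=(2/\pi+o(1))\Re\omega+O(n^{-1/2}).
\]
Also $k/n-1/2=(1/\pi+o(1))\gamma_k$. This proves \eqref{realpart}.

Recall that $\sigma^2\asymp\log n+\gamma_k^2L_n^\circ$ and $L_n^\circ=o(n)$. So Lemma \ref{lem:var} and \eqref{realpart} give $\var\Theta(\omega)=o(\sigma^2)$.

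The function $\omega\mapsto\Im\log(1-u/\omega^2)$ vanishes on the imaginary axis. Its first two derivatives are $O(\min(u,1))$ on compact subsets of $\C^+$. By \eqref{realpart}, its value at $\omega$ therefore differs from its value $\pi\varphi_{\gamma_k}(u)$ at $\omega_*$ by at most $(o(|\gamma_k|)+O(n^{-1/2}))\min(u,1)$. It is also Lipschitz in $u$. Using \eqref{bh}, we see that
\[
\sum_{i<j}\Big[\Im\log(1-|b_{ij}|^2/\omega^2)-\pi\varphi_{\gamma_k}(|h_{ij}|^2)\Big]
\]
has variance $O(K^8)+(o(\gamma_k^2)+O(1/n))L_n^\circ=o(\sigma^2)$.
\end{proof}

\section{Comparison with the Gaussian Divisible Model}\label{sec:comp}

Let $z_{a,j}=E_a+\ii2^j\eta_a$, for all $j\ge0$ with $2^j\eta_a\le1$. Fix a constant $0<\delta\le1/20$. In setting (I), we also require $4\delta\le\Im m(z_{a,j})$ for all $a,j$. Let $\chi_0$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1,\infty)$. For a Hermitian matrix $A$ define
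\begin{gather*}
\chi(A)=\prod_{a,j}\chi_0\big(\delta^{-2}|s_A(z_{a,j})-m(z_{a,j})|^2\big),\\
\mathbf Z(A)=\Big(\frac{\cN_A^*(z_a)-nF_*(E_a)}{\sigma_a},\ \frac{n\eta_a\Im s_A(z_a)}{\sigma_a}\Big)_{a=1}^d.
\end{gather*}
Let $\Omega$ be the event that $|s_A-m|\le\delta$ at every $z_{a,j}$. Because of the cutoff $\chi$, we never need a local semicircle law for $H$.

\begin{proposition}\label{prop:comp}
For fixed $\mathbf x\in\R^{2d}$, let $\Phi(A)=\chi(A)e^{\ii\mathbf x\cdot\mathbf Z(A)}$. In either setting,
\[
\E\Phi(H)-\E\Phi(H')=O(K^8/r)=o(1).
\]
\end{proposition}

The \emph{coordinates} of a matrix are its diagonal entries and the real (and, if $\beta=2$, imaginary) parts of the entries above the diagonal. A \emph{hybrid} is a matrix with independent coordinates, each distributed as in $H$ or as in $H'$, except for one coordinate, in position $ij$, which has a fixed value $x$. In setting (II) we require $|x|\le2c_0$. With $G$ the resolvent of the hybrid, put
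\[
\Gamma(z)=\max_{k,l\in\{i,j\}}|G_{kl}(z)|.
\]
A superscript $(S)$ means that the rows and columns in $S$ are removed. We keep the normalization $1/n$ in $s^{(S)}$.

\subsection{Resolvent Bounds}

\begin{lemma}\label{lem:res}
There is a constant $C_0\ge2$ such that, for every hybrid and every point $z=E+\ii\eta$ among the $z_{a,j}$,
\[
\Prob(\Omega,\ \Gamma(z)>C_0)\lesssim(n\eta)^{-5}.
\]
\end{lemma}

\begin{proof}[Proof in setting (I)]
On $\Omega$, interlacing gives $\Im s^{(S)}(z)\ge c$ for $|S|\le2$. Condition on a minor with $\Im s^{(i)}\ge c$, and put $P=(\Im G^{(i)})^{1/2}$. Then $\|P\|_{\rm HS}^2\ge cn$ and $\|P\|^2\le1/\eta$. By Schur's formula $|G_{ii}|^{-1}\ge\|P\mathbf a\|^2$, where $\mathbf a$ is column $i$ without its diagonal entry. For an independent copy $\mathbf a'$,
\[
\Prob(\|P\mathbf a\|\le\epsilon)^2\le\Prob(\|P(\mathbf a-\mathbf a')\|\le2\epsilon).
\]
The vector $\mathbf a-\mathbf a'$ has the law of $(\varepsilon_ld_l)_l$, where $d=\mathbf a-\mathbf a'$ and the $\varepsilon_l$ are independent signs. For a small constant $\delta_0$, every $l$ but at most one belongs to
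\[
I=\{l:\delta_0\le\sqrt n|d_l|\le1/\delta_0\}
\]
with probability at least $\delta_0$, independently. The numbers $\|Pe_l\|^2$ are at most $1/\eta$. By Chernoff's bound, $\sum_{l\in I}\|Pe_l\|^2\gtrsim n$ except with probability $e^{-cn\eta}$.

Condition on $d$ and on the signs outside $I$. The matrix with columns $d_lPe_l$, $l\in I$, has squared Hilbert--Schmidt norm $\gtrsim1$ and squared operator norm $\lesssim1/(n\eta)$. The small ball estimate \ref{rv} now gives
\[
\Prob(\Omega,\ |G_{ii}|>C)\lesssim e^{-cn\eta},
\]
uniformly in $x$. The same bound holds for $G_{jj}$ and, if $i\ne j$, for $G^{(i)}_{jj}$. The off-diagonal entries are then bounded using
\[
G_{ij}G_{ji}=G_{ii}\big(G_{jj}-G_{jj}^{(i)}\big),\qquad |G_{ij}-\overline{G_{ji}}|\le2\max(\Im G_{ii},\Im G_{jj}).\qedhere
\]
\end{proof}

\begin{proof}[Proof in setting (II)]
Form the graph of Lemma \ref{lem:cluster} from the entries other than $ij$, and add the edge $ij$ if $i\ne j$. Condition on this graph, on the entries on its edges, and on the diagonal. Up to probability $O(n^{-149})$, the components have at most $600$ vertices and the conditioned entries are at most $4c_0$ in modulus.

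We prove the following for every $D>0$, every union $T$ of a bounded number of components, and all $k,l\notin T$:
\begin{equation}\label{ind}
\Prob\big(\Omega,\ |G^{(T)}_{kl}(z)|>2\big)\lesssim(n\eta)^{-D}.
\end{equation}
Let $S$ be the union of $T$ and the components of $k$ and $l$. By Schur's formula, the block of $G^{(T)}$ on $S\setminus T$ is the inverse of
\[
A_{S\setminus T}-z-s^{(S)}-Z,\qquad Z=X^*G^{(S)}X-s^{(S)}.
\]
Here $\|A_{S\setminus T}\|\le1/10$. The matrix $X$ consists of the columns in $S\setminus T$ and the rows outside $S$. No edge leaves $S$, so its entries are independent and bounded by $n^{-1/10}$, with mean $O(n^{-3/2})$ and variance $1/n+O(n^{-3/2})$. On $\Omega$ we have $|s^{(S)}-m|\le1/10$, and $|z+m|=1/|m|\ge1$. So the block has norm at most $2$ unless $\|Z\|>1/10$.

Let $\Gamma_S$ be the largest modulus of an entry of $G^{(S)}(z)$. Condition on a minor with $|s^{(S)}|\le2$ and $\Gamma_S\le n^{1/20}$. By the Ward identity, each row and column of $G^{(S)}$ has squared norm at most $\Gamma_S/\eta$, and $\|G^{(S)}\|_{\rm HS}^2\le2n/\eta$. Center the entries of $X$ and let $p\ge4$. Decoupling and two applications of Rosenthal's inequality bound the $p$th moment of the off-diagonal part of each quadratic form in $Z$ by a constant times
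\[
(n\eta)^{-p/2}+n^{-(p-2)/10}\Gamma_S^{p/2}+n^{-(p-2)/5}\Gamma_S^p.
\]
The centered diagonal part has $p$th moment $\lesssim(n^{-1/5}\Gamma_S^2)^{p/2}+n^{-(p-1)/5}\Gamma_S^p$. The error in the variances contributes $O(n^{-1/2}\Gamma_S)$. The mean of each column has norm $O(1/n)$ and $\|G^{(S)}\|\le n$, so the terms involving means have $p$th moment $O(n^{-p/10})$. Altogether
\[
\E\|Z\|^p\lesssim(n\eta)^{-p/40}.
\]

Thus \eqref{ind} holds provided that $\Prob(\Omega,\Gamma_S>n^{1/20})\lesssim n^{-D}$ for every $D$. This is trivial if $\eta\ge n^{-1/20}$. Otherwise take the point $z'$ of our list with the same real part and $n^{1/50}\le\eta'/\eta<2n^{1/50}$. By \ref{mono}, $\Gamma_S>n^{1/20}$ forces some entry of $G^{(S)}(z')$ to exceed $2$. If \eqref{ind} is known at $z'$, with $S$ in place of $T$, this event has probability $\lesssim n^2(n^{1/50})^{-D'}$ on $\Omega$, for every $D'$. Since $\eta\ge1/n$, the induction ends after at most $50$ steps. Taking $T=\emptyset$ proves the lemma.
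\end{proof}

\subsection{Proof of Proposition \ref{prop:comp}}

For a hybrid, let $\Gamma_*$ be the maximum of $\Gamma$ over all the points $z_{a,j}$. For each $a$, suppose that $j_*$ is the highest level at which $\Gamma>C_0$. It is not the top level, where $\Gamma\le2$. By \ref{mono}, $\Gamma\le2^{j_*+1}C_0$ at all levels. By Lemma \ref{lem:res}, $\Prob(\Omega,j_*=j)\lesssim2^{-5j}$. Hence
\[
\E\big[\mathbf 1_\Omega(1+\Gamma_*)^4\big]\lesssim1.
\]

Let $\partial$ denote the derivative in the fixed coordinate. By the resolvent identity and \ref{mono}, for $1\le p\le4$,
\[
|\partial^p\tr\log(A-z)|+\eta\,|\partial^p\tr G(z)|\lesssim\Gamma(z)^p.
\]
Therefore $|\partial^p\mathbf Z|\lesssim\Gamma_*^p/r$. Since $n\eta_a\ge r$, also $\sum_{a,j}|\partial^ps_A(z_{a,j})|\lesssim\Gamma_*^p/r$. All derivatives of $\Phi$ vanish off $\Omega$. So if $f(x)$ denotes the expectation of $\Phi$ at the hybrid, then
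\[
|f^{(p)}(x)|\lesssim1/r,\qquad 1\le p\le4.
\]
In setting (I) this holds for all $x$. In setting (II) it holds for $|x|\le2c_0$. For other $x$ the derivatives are bounded by a power of $n$, and such values are reached below only with probability $O(e^{-cn})$.

We now exchange the coordinates one at a time. For an off-diagonal coordinate, let $\epsilon=(\beta n)^{-1/2}$ and let $\mathsf g$ be an independent standard normal variable. Since $\E Y=0$ and $\E Y^2\le1$,
\begin{align*}
\E f(\epsilon Y+\epsilon\sqrt t\,\mathsf g)-\E f(\epsilon Y)&=\frac{t\epsilon^2}2\E f''(\epsilon Y)+O(\epsilon^4/r)\\
&=\frac{t\epsilon^2}2f''(0)+O(\epsilon^4/r).
\end{align*}
The variables $\xi$ and $Y$ agree when $|\xi|>K$. On the complementary event both are $O(K^2)$, their first and third moments agree, and their second moments differ by $t$. Hence
\[
\E f(\epsilon\xi)-\E f(\epsilon Y)=\frac{t\epsilon^2}2f''(0)+O(K^8\epsilon^4/r).
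\]
So each off-diagonal exchange costs $O(K^8/(rn^2))$. A diagonal exchange adds an independent centered normal variable of variance $O(1/n)$, and costs $O(1/(rn))$. Summing over the coordinates completes the proof. \qed

\section{Proof of Main Results}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We begin with $H'$, and condition on $B$. With probability tending to one, Lemma \ref{lem:stab} applies to $g$ at all the points $z_{a,j}$; see Section \ref{sec:free} and Lemma \ref{lem:edge}. The parameter $N$ of Proposition \ref{prop:dbm} is then $\asymp r$ at $z_a$, and $\gtrsim2^jr$ at $z_{a,j}$. A union bound gives $\chi(H')=1$ with conditional probability $1-O(1/r)$. With the same probability, using \eqref{smooth} for the free convolution,
\begin{equation}\label{rep}
\cN^*_{H'}(z_a)=nF_B(E_a)-\frac1\pi M_t^{z_a}+O(r),\qquad n\eta_a\Im s_{H'}(z_a)=O(r).
\end{equation}

We next evaluate the logarithm in \eqref{cov} for the pair $z_a,z_b$. Write $\varrho_a=\Im m(z_a)$, and suppose $\varrho_a\ge\varrho_b$.
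\begin{itemize}
\item Suppose $\omega(z_b)$ lies in the smaller disc of Lemma \ref{lem:stab} for $z_a$. Then $|\omega(z_a)-\overline{\omega(z_b)}|\asymp\varrho_a$ and $|z_a-z_b|\asymp\varrho_a|\omega(z_a)-\omega(z_b)|\lesssim\varrho_a^2$.
\item Otherwise $|\omega(z_a)-\omega(z_b)|\gtrsim\varrho_a$ and $|z_a-z_b|\gtrsim\varrho_a^2$. Conjugating $\omega(z_b)$ and $z_b$ changes these distances only by bounded factors.
\end{itemize}
In both cases the logarithm is $\log^+(\varrho_a^2/|z_a-\bar z_b|)+O(1)$.

If $|E_a-E_b|\le c\varrho_a^2$ for a small $c$, then $n\varrho_a^3\asymp\hat k_a\asymp\hat k_b$, and by \eqref{Ea}
\[
n\varrho_a|z_a-\bar z_b|\asymp r+\big|k_a-k_b+O(\sigma_a+\sigma_b)\big|.
\]
Otherwise $|k_a-k_b|\gtrsim\hat k_a$, and both the logarithm and $R(k_a,k_b)$ are $O(1)$. Hence, with probability tending to one,
\[
\langle M^{z_a},M^{z_b}\rangle_t=\beta^{-1}R(k_a,k_b)+O(\log(\sigma_a+\sigma_b))=\beta^{-1}R(k_a,k_b)+o(\sigma_a\sigma_b).
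\]

Pass to a subsequence along which the ratios $R(k_a,k_b)/(\sigma_a\sigma_b)$ converge. By the central limit theorem for continuous martingales, the conditional law of $(M_t^{z_a}/(\pi\sigma_a))_a$ given $B$ converges in probability to a fixed centered normal law. Its covariance is the limit of $R(k_a,k_b)/(\beta\pi^2\sigma_a\sigma_b)$.

It remains to add $n(F_B(E_a)-F_*(E_a))/\sigma_a$, which is a function of $B$. In setting (II) it tends to zero by Lemma \ref{lem:edge}. In setting (I), Lemma \ref{lem:bulk} writes it, up to $o_\Prob(1)$, as a sum of independent centered terms of size $O(1/\sigma_a)$. These sums have covariance $(V(k_a,k_b)+O(1))/(\sigma_a\sigma_b)$, so they are jointly normal in the limit by Lindeberg's theorem.

By \eqref{rep}, the first components of $\mathbf Z(H')$ therefore converge to $N(0,\Lambda)$, and the second components converge to zero. The limit does not depend on the subsequence.

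Proposition \ref{prop:comp} with $\mathbf x=0$ gives $\E\chi(H)\to1$. For general $\mathbf x$ it then shows that $\mathbf Z(H)$ has the same limit as $\mathbf Z(H')$. By \eqref{smooth}, $\cN(E_a)-\cN_H^*(z_a)=o_\Prob(\sigma_a)$, and the result follows.
\end{proof}

Since $\lambda_k\le E$ exactly when $\cN(E)\ge k$, Proposition \ref{prop:main} and \eqref{Ea} give
\begin{equation}\label{dual}
\Prob(\lambda_{k_a}\le E_a,\ 1\le a\le d)\longrightarrow\Prob(Z_a\le x_a,\ 1\le a\le d),\qquad Z\sim N(0,\Lambda).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Define $c_a$ by $F_{\rm av}(c_a)=k_a/n$. Since $F_{\rm av}\to F$ and $F_{\rm av}'\to\rho$, the energies $E_a=c_a+x_a\sigma_a/(n\rho_{k_a})$ satisfy \eqref{Ea}. So \eqref{dual} gives the limit theorem with centering $c_a$. It follows that
\[
n(\med\lambda_{k_a}-c_a)=o(\sigma_a),
\]
and we may center at the medians instead.

In the bulk, $\psi_E(u)$ and $\partial_E\psi_E(u)$ are $O(\min(u^2,u))$. So Lemma \ref{lem:shift} gives
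\[
n\rho_{k_a}(c_a-\gamma_{k_a})=\frac{n^2}2\E\psi_{\gamma_{k_a}}(|h|^2)+O(K^8)+o(L_n).
\]
Since $K^8=o(\sqrt{\log n})$ and $\sigma_a\lesssim\sqrt{\log n}+L_n$, this proves \eqref{median}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
Under \eqref{M} we have $L_n=o(\sqrt{\log n})$. Then $V=o(\log n)$, and the right side of \eqref{median} is $o(\sqrt{\log n})$. Theorem \ref{thm:gen} gives (b) and the joint limit. Clearly (b) implies (c).

Assume (c). Then $\med X_k\to0$, so the left side of \eqref{median} is $o(\sqrt{\log n})$. We have $\gamma_k=1+O(1/n)$, and
\[
-\psi_1(u)=\rho(1)\int_0^u\frac{x+x^2}{1+x+x^2}\ud x\asymp\min(u^2,u).
\]
So \eqref{median} gives $L_n=o(L_n+\sqrt{\log n})$. Hence $L_n=o(\sqrt{\log n})$, which is \eqref{M}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Assume \eqref{M} and \eqref{T}. Set $\xi$ and $\zeta$ to zero where they exceed $c_0\sqrt n/2$ in modulus, and center them. Then divide both by the standard deviation $\varsigma$ of the truncated $\xi$. The resulting matrix $\hat H$ belongs to setting (II).

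By \eqref{T} and $\E\zeta^2<\infty$, only $O_\Prob(1)$ entries were truncated. The subtracted means are $O(n^{-3/2})$ for $\xi$ and $O(n^{-1/2})$ for $\zeta$, and $\varsigma=1+O(1/n)$. So $H-\varsigma\hat H$ is the sum of a matrix of rank $O_\Prob(1)$ and a matrix of norm $O(1/n)$. For $|E|\le2$ it follows that
\[
\cN_{\hat H}(E-C/n)-O_\Prob(1)\le\cN_H(E)\le\cN_{\hat H}(E+C/n)+O_\Prob(1).
\]
Take $E_a=\gamma_{k_a}+x_a\sigma_a/(n\rho_{k_a})$. The energies $E_a\pm C/n$ satisfy \eqref{Ea}, and $\sigma_a\to\infty$. Proposition \ref{prop:main} for $\hat H$ therefore gives \eqref{dual} for $H$. This is the stated joint limit.

Conversely, \eqref{M} is necessary by Theorem \ref{thm:bulk}. Suppose that \eqref{M} holds and \eqref{T} fails. Let $\nu_n$ be the expected number of pairs $i<j$ with $|h_{ij}|>3$. Then $\nu_n\to\infty$ along a subsequence, while $\nu_n\le L_n=o(\sqrt{\log n})$. Along this subsequence, with probability tending to one, there are between $\nu_n/2$ and $2\nu_n$ such pairs, and they are disjoint.

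Condition on their positions. The principal submatrix on their indices is a direct sum of $2\times2$ blocks, each with an eigenvalue larger than $3$, plus a matrix whose expected squared Hilbert--Schmidt norm is $O(\nu_n^2/n)$. By interlacing, $H$ has at least $\nu_n/2$ eigenvalues above $5/2$ with probability tending to one. For $k=n-\lfloor\nu_n/4\rfloor$ we then have $\hat k\to\infty$, but $X_k\to\infty$ in probability along the subsequence.
\end{proof}

\appendix
\section{Standard Results}\label{app}

Here $G=(A-z)^{-1}$, with $A$ Hermitian and $\eta=\Im z>0$.

\begin{enumerate}
\renewcommand{\theenumi}{(A\arabic{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\item \emph{Interlacing.} Removing a row and column changes $\tr G$ by $O(1/\eta)$. A Hermitian perturbation of rank $q$ changes the counting function by at most $q$, $\Im\tr\log(A-z)$ by at most $\pi q$, and $\tr G$ by $O(q/\eta)$.

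\item\label{mono} \emph{Ward identity and monotonicity} (see \cite{bk}). We have $\sum_l|G_{kl}|^2=\sum_l|G_{lk}|^2=\Im G_{kk}/\eta$. Hence, if $\Gamma=\max_{k,l\in S}|G_{kl}|$ for a set $S$, then $|(G^2)_{kl}|\le\Gamma/\eta$ for $k,l\in S$. Consequently $\eta\,\Gamma(E+\ii\eta)$ is nondecreasing in $\eta$.

\item\label{biane} \emph{Subordination} (Biane \cite{bi}). Let $\mu$ be a probability measure with Stieltjes transform $g$, and let $t>0$. For each $z\in\C^+$, the equation $\omega-tg(\omega)=z$ has exactly one solution in $\C^+$. The map $z\mapsto g(\omega(z))$ is the Stieltjes transform of the free convolution of $\mu$ with the semicircle law of variance $t$, and this convolution has a continuous density.

\item\label{rv} \emph{Small ball estimate} (\cite[Corollary 2.4]{rv}, where it is attributed to Lata{\l}a et al.). For a real or complex matrix $P$, a vector $\varepsilon$ of independent uniform signs, and any vector $w$,
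\[
\Prob\big(\|P\varepsilon-w\|<\tfrac12\|P\|_{\rm HS}\big)\le2\exp\big(-c\|P\|_{\rm HS}^2/\|P\|^2\big).
\]

\item\label{bvh} \emph{Norm bound} (Bandeira and van Handel \cite[Section 3]{bvh}). Let $A$ be an $n\times n$ real symmetric matrix with independent centered entries bounded by $\sigma_*$, and suppose $\sum_j\E a_{ij}^2\le\sigma^2$ for all $i$. Then
\[
\Prob(\|A\|\ge C\sigma+x)\le n\exp\big(-x^2/(C\sigma_*^2)\big).
\]
The Hermitian case follows, up to constants, by applying this to the symmetric dilations of the real and imaginary parts of the upper triangle.

\item \emph{Efron--Stein inequality.} If $f$ is a function of independent variables and $f_i$ does not depend on the $i$th variable, then $\var f\le\sum_i\E|f-f_i|^2$.

\item \emph{Rosenthal's inequality and decoupling} (see \cite{dg}). For independent centered vectors $V_k$ in a Hilbert space and $p\ge2$,
\[
\E\Big\|\sum V_k\Big\|^p\le C_p\Big(\sum\E\|V_k\|^2\Big)^{p/2}+C_p\sum\E\|V_k\|^p.
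\]
For independent centered $x_k$ and an independent copy $(x_k')$, the $p$th moment of $\sum_{k\ne l}a_{kl}\bar x_kx_l$ is at most $C_p$ times that of $\sum_{k\ne l}a_{kl}\bar x_kx_l'$.
\end{enumerate}

\end{document}
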